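# On monotone matrix estimation using description lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matrices that increase along rows and columns, possibly after both have been shuffled, are a standard nonparametric model for images, crowdsourcing and tournaments. The known upper and lower bounds on their minimax risk differ by logarithmic factors. This paper closes the gap, for known and for unknown orderings. In particular, if each pair of $n$ strongly stochastically transitive players meets with probability $p$, the minimax mean squared error for the winning probabilities has exact order $\min\{1,1/(np)\}$. The proofs encode a monotone function through a segmentation that costs a bounded number of bits per region. This also confirms a conjecture of Gao and Wellner on the entropy of monotone functions. The isotonic least squares estimator is shown not to be rate optimal: on an $n\times n$ image it loses a factor of exact order $(\ln n)^{3/4}$.

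## 1. Introduction

Monotone matrix estimation is the recovery, from noisy entries, of a matrix whose values increase along every row and every column. When the order of the rows and columns is known, this is isotonic regression for an image. When it is unknown, the model describes workers answering questions or players meeting in a tournament. In the last setting it is called strong stochastic transitivity (SST).

For an $n\times n$ matrix with entries in $[0,1]$ and noise of constant variance, the minimax mean squared error is at least of order $1/n$. All upper bounds known to me are larger by a logarithmic factor. For known orderings, Chatterjee, Guntuboyina and Sen (2018) lose $(\ln n)^4$ with least squares, and Deng and Zhang (2020) lose $\ln n$ with a block estimator. The tree bounds of Chatterjee and Goswami (2021) for images of bounded variation reduce the loss to $(\ln n)^{1/2}$. For the SST model, studied by Chatterjee (2015), Shah et al. (2017) placed the risk between $1/n$ and $(\ln n)^2/n$. Logarithmic gaps remain in the extensions by Chatterjee and Mukherjee (2019), Mao, Pananjady and Wainwright (2020), Pananjady and Samworth (2022) and Pilliat, Carpentier and Verzelen (2023). Mao, Weed and Rigollet (2018) closed the gap for the narrower noisy sorting model.

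This paper finds the exact rates. Its proof of Theorem 3.2 shares a refinement step with the analysis of minimum description length (MDL) segmentation by Aue and Lee (2011), which builds on Yao (1988). There a segmentation is charged for the length of its description, and a passage to the common refinement with the truth shows that the charge exceeds what can be gained by fitting noise. A monotone image has no true segmentation. It does, however, have a good approximate one at every precision, and this can be described without paying $\ln n$ per region. A second segmentation, of the rows and columns into groups, avoids paying $\ln n$ for each unknown rank.

Section 2 introduces the models and estimators, and Section 3 states the main results. Section 4 applies them to tournaments and Section 5 concludes. All proofs are in the Appendix.

## 2. Background

Let $m\ge k\ge1$. Denote by $\mathcal M$ the set of $m\times k$ matrices with entries in $[0,1]$ that are nondecreasing in both indices. For permutations $\pi,\rho$, let $M_{\pi,\rho}$ have entries $M_{\pi(i),\rho(j)}$. Let $\mathcal P$ be the set of all $M_{\pi,\rho}$ with $M\in\mathcal M$. The data are
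$$
Y_{ij}=F_{ij}+\varepsilon_{ij},\qquad (i,j)\in\Omega,
$$
where each entry belongs to $\Omega$ with probability $p$, independently of the other entries and of the noise. The $\varepsilon_{ij}$ are independent and satisfy $E e^{\lambda\varepsilon_{ij}}\le e^{\lambda^2\sigma^2/2}$ for all real $\lambda$. In the *Gaussian model* they are $N(0,\sigma^2)$. In the *Bernoulli model* $Y_{ij}\in\{0,1\}$ and $\sigma=1/2$. We assume throughout that $p=1$ or $\sigma\ge1/2$, and put
$$
\tau^2=\sigma^2/p .
$$

With $\|\cdot\|$ the Frobenius norm, the minimax risk of a class $\mathcal A$ is
$$
\mathcal R(\mathcal A)=\inf_{\hat F}\sup_{F\in\mathcal A}E\|\hat F-F\|^2 .
$$
The letters $c,C$ denote positive constants, absolute unless indicated. The symbol $\asymp$ means equality up to such constants.

Two estimators are of special interest when $m=k=n$ and $p=1$. For the first, place the image in a corner of an $N\times N$ grid, where $N$ is the smallest power of two with $N\ge n$. A *quadtree segmentation* $T$ arises by repeatedly cutting squares of pixels into four equal squares. Let $|T|$ be its number of regions, and let $\mathrm{RSS}_T$ be the residual sum of squares when the sample mean is fitted on each region. The estimate $\hat F_{\rm MDL}$ is the fit for a minimizer of
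$$
\mathrm{MDL}(T)=\frac{\mathrm{RSS}_T}{2\sigma^2}+12|T|. \tag{1}
$$
Bottom-up pruning finds it in $O(n^2)$ operations. Criteria of this kind go back to Donoho (1997) and Barron, Birgé and Massart (1999). Unlike the criterion studied by Aue and Lee, (1) contains no $\ln n$.

The second estimator is the isotonic least squares estimate $\tilde F=\Pi Y$. Here $\Pi$ is the projection onto the cone of all real matrices that are nondecreasing in both indices.

## 3. Main results

In short, the logarithmic factors can be removed from the minimax bounds, but not from the bounds for least squares.

### 3.1. Entropy of monotone functions

Let $\mathcal F_d$ be the class of coordinatewise nondecreasing functions $[0,1]^d\to[0,1]$. Gao and Wellner (2007) determined its metric and bracketing entropies in $L^q$ for $q\neq d/(d-1)$. At the critical exponent they proved a lower bound $c_d\delta^{-d}$ and an upper bound with an extra logarithmic factor, which they conjectured to be unnecessary. They removed it for metric entropy when $d\ge3$. This left open bracketing entropy in every dimension, and metric entropy in the case $d=q=2$ needed here.

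**Theorem 3.1.** *Let $d\ge2$, $q=d/(d-1)$ and $0<\delta\le1$. Then $\mathcal F_d$ is covered by at most $\exp(C_d\delta^{-d})$ brackets $[l,u]$ with $\|u-l\|_{L^q}\le\delta$.*

Both entropies therefore have exact order $\delta^{-d}$.

### 3.2. Optimality of MDL segmentation

**Theorem 3.2.** *In the Gaussian model with $m=k=n$ and $p=1$,*
$$
\sup_{F\in\mathcal M}E\|\hat F_{\rm MDL}-F\|^2\le C(\sigma n+\sigma^2).
$$

By the next theorem, this is the minimax rate whenever $1/n\le\sigma\le n$.

### 3.3. Minimax rates for known and unknown orderings

Define
$$
\psi=\min\bigl\{\tau\sqrt{mk},\ \tau^{4/3}m^{1/3}k,\ \tau^2mk\bigr\}.
$$

**Theorem 3.3.** *In the Gaussian and Bernoulli models, for all $m\ge k\ge 1$,*
$$
\mathcal R(\mathcal M)\asymp\min\{mk,\psi\},\qquad
\mathcal R(\mathcal P)\asymp\min\{mk,\ \psi+\tau^2m\}.
$$
*The upper bounds hold for every noise distribution allowed in Section 2.*

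An unknown ordering thus costs as much as one additional parameter per row, although naming it takes about $m\ln m$ nats. The reason is that only codewords near the truth compete with it, and there are few of these. Mao, Weed and Rigollet (2018) used such a local count for noisy sorting. Here it has to hold for every monotone matrix.

### 3.4. Least squares estimation is suboptimal

**Theorem 3.4.** *Consider the Gaussian model with $m=k=n$ and $p=\sigma=1$. For large $n$,*

*(a)* $\displaystyle\sup_{F\in\mathcal M}E\|\tilde F-F\|^2\asymp n(\ln n)^{3/4}$;

*(b) if $F$ is constant, then* $E\|\tilde F-F\|^2\asymp(\ln n)^{7/2}$.

The quantity in (b) is the statistical dimension of the monotone cone. It was previously known to lie between $(\ln n)^2$ and $(\ln n)^8$; see Han et al. (2019).

## 4. Pairwise comparisons

Let $F_{ij}$ be the probability that player $i$ beats player $j$, so that $F_{ij}+F_{ji}=1$. The SST class $\mathcal S$ consists of the $n\times n$ matrices of this kind that admit a ranking with the following property: if $i$ is ranked above $j$, then $F_{il}\ge F_{jl}$ for all $l$. Each pair plays once with probability $p$, and all pairs and outcomes are independent.

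**Theorem 4.1.** *For all $n\ge2$ and $0<p\le1$,*
$$
n^{-2}\,\mathcal R(\mathcal S)\asymp\min\{1,\ 1/(np)\}.
$$

In particular, the winning probabilities can be estimated consistently if and only if $np\to\infty$.

## 5. Concluding remarks

The minimax rates for monotone matrices contain no logarithms, whether or not the orderings are known. For a square image with known orderings, the rate is attained by a segmentation computed in time linear in the number of pixels, and it is missed by least squares.

The estimator for unknown orderings searches an exponentially large codebook. Polynomial-time procedures are studied by Liu and Moitra (2020) and Pilliat, Carpentier and Verzelen (2023), and this paper does not decide whether one can attain the exact rate. The constants have not been optimized.

## Appendix: Proofs

### A.1. Proof of Theorem 3.1

Extend $f\in\mathcal F_d$ to $\mathbb R^d$ by projecting each coordinate onto $[0,1]$. For a dyadic cube $Q=a+[0,\ell)^d\subset[0,1)^d$, put
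$$
w(Q)=\ell^{d-1}\{f(a+\ell\mathbf 1)-f(a)\}.
$$
Call $Q$ *heavy* if $w(Q)>t$. The following count is similar in spirit to the weak-type bound of Cohen et al. (1999) for Haar coefficients. Because $w$ increases with the cube, it also controls the size of a whole tree.

**Lemma A.1.** *For every $t>0$ there are at most $2^{d+2}/t$ heavy cubes.*

*Proof.* For $z\in\mathbb R^{d-1}$, the function $g(s)=f(z_1+s,\dots,z_{d-1}+s,s)$ is nondecreasing. For a dyadic interval $I=[u,v]$ of length at most one, put
$$
I^*=(g(u),g(v)],\qquad \Delta(I)=g(v)-g(u),\qquad \theta(I)=\tfrac t2|I|^{1-d}.
$$
We first show that
$$
\sum_{I:\,\Delta(I)>\theta(I)}\theta(I)\le2. \tag{2}
$$
The left side is the integral over $y\in[0,1]$ of $\sum\theta(I)/\Delta(I)$, where the sum runs over those $I$ with $y\in I^*$ and $\Delta(I)>\theta(I)$. For fixed $y$ these intervals are nested and have distinct lengths. There are finitely many, since $\Delta\le1$. If $I_0$ is the shortest, then each of them satisfies
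$$
\Delta(I)\ge\Delta(I_0)>\theta(I_0),\qquad \theta(I)\le\theta(I_0)\,|I_0|/|I|.
$$
The sum is therefore at most $1+\frac12+\frac14+\cdots=2$, which proves (2).

Now let $B(Q)=\prod_{i<d}[a_i-a_d,\,a_i-a_d+\ell)$. This is a subset of $[-1,1]^{d-1}$ of measure $\ell^{d-1}$. If $z\in B(Q)$, then $g(a_d-\ell)\le f(a)$ and $g(a_d+\ell)\ge f(a+\ell\mathbf 1)$. So if $Q$ is heavy, one of the dyadic intervals $[a_d-\ell,a_d]$ and $[a_d,a_d+\ell]$ satisfies $\Delta(I)>\theta(I)$.

Given $z$ and $I$, there are two possible values of $a_d$, and each determines $Q$. Hence (2) gives
$$
\sum_{Q\text{ heavy}}\ell^{1-d}\,1\{z\in B(Q)\}\le\frac8t .
$$
Integrating over $z\in[-1,1]^{d-1}$ completes the proof. ∎

We now encode $f$ along a tree, in the manner of Birman and Solomjak (1967) and Cohen et al. (2001). Fix $t\le1$. The parent of a heavy cube is heavy, so cutting all heavy cubes produces a tree with at most $C_d/t$ nodes. Its leaves partition $[0,1)^d$.

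For a node $Q$, put $s=t\ell^{1-d}$ and attach the labels
$$
u(Q)=\lfloor f(a)/s\rfloor,\qquad v(Q)=\lceil f(a+\ell\mathbf 1)/s\rceil .
$$
Then $v(Q)-u(Q)\le w(Q)/t+2$. On a leaf, $f$ lies in the interval $[su(Q),sv(Q)]$, whose length is at most $3s$. On the null set $[0,1]^d\setminus[0,1)^d$, use the interval $[0,1]$. This defines a bracket.

Each leaf contributes at most $(3s)^q\ell^d=(3t)^q$ to the $q$th power of the size of the bracket. The size is therefore at most $C_dt^{1-1/q}=C_dt^{1/d}$.

To describe the bracket, spend one bit per node on the shape of the tree, and $C/t$ bits on the labels of the root. Given the labels of a heavy cube $Q$, each label of a child lies in a known set of at most $v(Q)-u(Q)+2$ integers. It therefore costs at most $4+\log_2\{w(Q)/t\}$ bits. By Lemma A.1,
$$
\sum_{Q\text{ heavy}}\log_2\frac{w(Q)}t\le\sum_{j\ge0}\#\{Q:w(Q)>2^jt\}\le\frac{2^{d+3}}t .
$$
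The whole description thus has at most $C_d/t$ bits. Taking $t$ to be a small multiple of $\delta^d$ proves the theorem. ∎

### A.2. Proof of Theorem 3.2

Write $\hat F=\hat F_{\rm MDL}$, and let $\hat T$ be the selected segmentation. Fix a segmentation $T$, and let $G$ be obtained by averaging $F$ over its regions. Minimality of (1) gives
$$
\|\hat F-F\|^2\le\|G-F\|^2+2\langle\varepsilon,\hat F-G\rangle+24\sigma^2(|T|-|\hat T|). \tag{3}
$$

For a segmentation $T'$, consider the matrices that are constant on the regions of the common refinement of $T$ and $T'$. Let $\chi^2(T')$ be the squared norm of the projection of $\varepsilon/\sigma$ onto this space. Every region of the refinement is a region of $T$ or of $T'$, so
$$
Ee^{\chi^2(T')/4}\le2^{(|T|+|T'|)/2}.
$$
One bit per node describes $T'$, using at most $4|T'|/3$ bits. Kraft's inequality then gives $\sum_{T'}e^{-|T'|}\le1$. Consequently
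$$
Z=\max_{T'}\{\chi^2(T')-2|T|-6|T'|\}
$$
satisfies $Ee^{Z/4}\le1$, and so $EZ\le0$.

Since $\hat F-G$ is constant on the regions of the refinement of $T$ and $\hat T$,
$$
2\langle\varepsilon,\hat F-G\rangle\le4\sigma^2\chi^2(\hat T)+\tfrac12\|\hat F-F\|^2+\tfrac12\|G-F\|^2 .
$$
Substituting this into (3) yields
$$
E\|\hat F-F\|^2\le3\|G-F\|^2+64\sigma^2|T|. \tag{4}
$$

Define $f\in\mathcal F_2$ by $f(x)=F_{ij}$, where $i=\min\{\lfloor Nx_1\rfloor+1,n\}$ and $j=\min\{\lfloor Nx_2\rfloor+1,n\}$. Take $t=\sigma/N$, and let $T$ result from cutting all heavy squares with more than one pixel. By Lemma A.1, $|T|\le1+48/t\le1+96n/\sigma$.

A region of side $\ell>1/N$ has at most $(N\ell)^2$ pixels, and their values differ by at most $t/\ell$. It therefore contributes at most $\sigma^2$ to $\|G-F\|^2$. Single pixels contribute nothing. Hence $\|G-F\|^2\le\sigma^2|T|$, and (4) gives the result. ∎

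### A.3. Proofs of Theorems 3.3 and 4.1

Let $\mathcal C\subset\mathcal M$ be a smallest $\delta$-net of $\mathcal M$, and put $H(\delta)=\ln|\mathcal C|$. Then
$$
H(\delta)\le C\min\bigl\{mk/\delta^2,\ k\sqrt{mk}/\delta\bigr\}. \tag{5}
$$
For the first bound, view matrices as step functions and apply Theorem 3.1 with $d=2$ and radius $\delta/\sqrt{mk}$. If this radius exceeds one, a single matrix suffices. For the second, treat each column separately. Monotone functions $[0,1]\to[0,1]$ are covered by $e^{C/\eta}$ brackets of $L^2$ size $\eta$ [van der Vaart and Wellner (1996), Theorem 2.7.5], and we take $\eta=\delta/\sqrt{mk}$.

The next lemma is a version of the argument of Barron and Cover (1991). Put $\mathrm{RSS}(A)=\sum_\Omega(Y_{ij}-A_{ij})^2$.

**Lemma A.2.** *Let $\hat F$ minimize $\mathrm{RSS}$ over a finite list $\mathcal N$ of matrices with entries in $[0,1]$. Then*
$$
E\|\hat F-F\|^2\le8\min_{A\in\mathcal N}\|A-F\|^2+64\tau^2\ln S,\qquad S=\sum_{A\in\mathcal N}e^{-\|A-F\|^2/(64\tau^2)} .
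$$
*This remains true if the entries fall into two groups and independence holds only within each group.*

*Proof.* Let $D(A)=\mathrm{RSS}(A)-\mathrm{RSS}(F)$, so that $ED(A)=p\|A-F\|^2$. An entry with $A_{ij}-F_{ij}=x$ contributes $D_{ij}=x^2-2x\varepsilon_{ij}$ if it is observed, and $D_{ij}=0$ otherwise. Hence
$$
Ee^{-D_{ij}/(4\sigma^2)}\le1-p+pe^{-x^2/(8\sigma^2)}\le e^{-x^2/(16\tau^2)} .
$$
The last step is clear if $p=1$. If $\sigma\ge1/2$, it follows from $1-e^{-y}\ge y/2$ on $[0,1]$. Multiplying within each group and applying the Cauchy–Schwarz inequality gives
$$
Ee^{-D(A)/(8\sigma^2)}\le e^{-\|A-F\|^2/(32\tau^2)} .
$$
Therefore $Z=\sum_A\exp\{\|A-F\|^2/(64\tau^2)-D(A)/(8\sigma^2)\}$ has mean at most $S$. For every $A\in\mathcal N$ we have $D(\hat F)\le D(A)$, and so
$$
\frac{\|\hat F-F\|^2}{64\tau^2}\le\frac{D(A)}{8\sigma^2}+\ln Z .
$$
Take expectations and apply Jensen's inequality. ∎

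**Lemma A.3.** *Let $r_1\le\dots\le r_m$ be vectors ordered coordinatewise. There are integer labels $\gamma(i)$ such that $\|r_i-r_j\|\le\tau$ whenever $\gamma(i)=\gamma(j)$, and such that for all $i,j$,*
$$
\|r_i-r_j\|^2\ge\tau^2\bigl(|\gamma(i)-\gamma(j)|-1\bigr)_+ .
$$

*Proof.* Let $s_1=1$, and let $s_{a+1}$ be the first index $i>s_a$ with $\|r_i-r_{s_a}\|>\tau$, or $m+1$ if there is none. Put $\gamma(i)=a$ for $s_a\le i<s_{a+1}$.

If $i\le j$ both have label $a$, then $0\le r_j-r_i\le r_j-r_{s_a}$. This gives the first claim. If their labels are $a<b$, then
$$
r_j-r_i\ge\sum_{l=a+1}^{b-1}(r_{s_{l+1}}-r_{s_l}).
$$
The summands are nonnegative vectors of norm greater than $\tau$. Their inner products are nonnegative, which gives the second claim. ∎

**Lemma A.4.** *For every $\delta>0$ there is a list $\mathcal N\subset\mathcal P$ such that, for all $F\in\mathcal P$,*
$$
\min_{A\in\mathcal N}\|A-F\|\le\delta+2\tau\sqrt m,\qquad \ln S\le H(\delta)+14m .
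$$

*Proof.* For each $M\in\mathcal C$, label the rows by $\gamma$ and the columns by $\gamma'$, using Lemma A.3. Call $(\gamma\circ\pi,\gamma'\circ\rho)\in\mathbb Z^{m+k}$ the *signature* of $(\pi,\rho)$. For each $M$ and each signature that occurs, put one matrix $M_{\pi,\rho}$ with that signature into $\mathcal N$.

Two permuted copies of $M$ with the same signature are within distance $\tau\sqrt m+\tau\sqrt k$ of each other. This proves the first claim.

For the second, fix $M$. Among the members of $\mathcal N$ derived from $M$, let $A_0=M_{\pi_0,\rho_0}$ be closest to $F$, and let $A=M_{\pi,\rho}$ be arbitrary. Then $\|A-F\|\ge\|A-A_0\|/2$.

The $i$th rows of $A$ and $A_0$ are rearrangements of the rows $r_{\pi(i)}$ and $r_{\pi_0(i)}$ of $M$, both of which are nondecreasing. By the rearrangement inequality,
$$
\|A-A_0\|^2\ge\sum_i\|r_{\pi(i)}-r_{\pi_0(i)}\|^2 .
$$
The analogous bound holds for columns. Let $z\in\mathbb Z^{m+k}$ be the difference of the two signatures. Averaging the two bounds and using Lemma A.3 gives
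$$
\|A-F\|^2\ge\frac{\tau^2}8\sum_{l=1}^{m+k}(|z_l|-1)_+ .
$$
Since $z$ determines $A$, the total contribution of $M$ to $S$ is at most
$$
\Bigl(\sum_{z\in\mathbb Z}e^{-(|z|-1)_+/512}\Bigr)^{m+k}\le1027^{m+k}\le e^{14m}.
$$
Summing over $M\in\mathcal C$ finishes the proof. ∎

*Upper bounds.* For $\mathcal M$, Lemma A.2 with $\mathcal N=\mathcal C$ gives risk at most $C\{\delta^2+\tau^2H(\delta)\}$. For $\mathcal P$, Lemma A.4 gives the same bound plus $C\tau^2m$. By (5), the choices $\delta^2=\tau\sqrt{mk}$ and $\delta^2=\tau^{4/3}m^{1/3}k$ produce the first two terms of $\psi$.

A constant estimate has risk at most $mk$. The bound $C\tau^2mk$ is attained by $Y$ if $p=1$, and by a constant estimate otherwise, because then $\tau\ge1/2$.

For Theorem 4.1, note that $\mathcal S\subset\mathcal P$: order the rows from worst to best and the columns from best to worst. Set $Y_{ji}=1-Y_{ij}$ for each game played. Add the fixed terms $p(1/2-A_{ii})^2$ to $\mathrm{RSS}(A)$; these obey the bounds used for the $D_{ij}$. Lemma A.2 applies with the two triangles as groups and $\tau^2=1/(4p)$. The resulting risk is at most $C(\tau n+\tau^2n)\le Cn/p$. The bound $n^2$ is trivial.

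*Lower bounds.* Consider matrices $F,F'$ with entries in $[1/4,3/4]$. In both models, the Kullback–Leibler divergence between the corresponding laws is at most $2\|F-F'\|^2/\tau^2$.

Suppose a class contains the matrices $F^0+\sum_{l\le\nu}\omega_lh_l$ for all $\omega\in\{0,1\}^\nu$, and that their entries lie in $[1/4,3/4]$. Suppose also that the $h_l$ have disjoint supports and common squared norm $s^2\le\tau^2/4$. Neighboring laws are then within total variation distance $1/2$. Assouad's lemma [Tsybakov (2009), Theorem 2.12] shows that the minimax risk is at least $\nu s^2/16$.

For $\mathcal M$, take integers $1\le b\le a\le m$ with $b\le k$. Split the rows into $a$ and the columns into $b$ consecutive groups of nearly equal size. On the cell $(u,v)$, use the value
$$
\frac14+\frac{u+v-2+\omega_{uv}x_{uv}}{4a},\qquad x_{uv}\in[0,1].
$$
These matrices belong to $\mathcal M$. Each cell has at least $mk/(4ab)$ entries, so we can arrange $s^2=\min\{\tau^2/4,\ mk/(64a^3b)\}$. Hence
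$$
\mathcal R(\mathcal M)\ge c\min\{\tau^2ab,\ mk/a^2\}.
$$
Put $x=(mk/\tau^2)^{1/4}$ and $y=(m/\tau^2)^{1/3}$. There are three cases.

- If $x<1$, take $a=b=1$ to obtain $cmk$.
- If $1\le x\le k$, take $a=b=\lfloor x\rfloor$ to obtain $c\tau\sqrt{mk}$.
- If $x>k$, then $y>k$. Take $b=k$ and $a=\min\{\lfloor y\rfloor,m\}$. This gives $c\tau^{4/3}m^{1/3}k$ if $y\le m$, and $c\tau^2mk$ otherwise.

The class $\mathcal P$ contains $\mathcal M$. It also contains the matrices $F_{ij}=1/2+h\omega_i$ with $h=\min\{1/4,\ \tau/(2\sqrt k)\}$. These give the further bound $c\min\{mk,\tau^2m\}$, which completes the proof of Theorem 3.3.

For $\mathcal S$, use $F_{ij}=1/2+h(\omega_i-\omega_j)$, where $\omega_i=0$ for $i>n/2$ and $h^2=\min\{1/16,\ 1/(11np)\}$. Changing one $\omega_i$ gives divergence at most $16nph^2/3<1/2$. Apply Assouad's lemma to the loss on the entries with $i\le n/2<j$. This gives risk at least $cn^2h^2$, which proves Theorem 4.1. ∎

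### A.4. Proof of Theorem 3.4

Put $L=(\ln n)^{3/4}$, and write $\varepsilon(U)$ for the sum of the noise over a set $U$ of pixels. An *upper set* of a rectangle $R$ is a subset that contains, with each pixel, all coordinatewise larger pixels of $R$. Its complement in $R$ is a *lower set*. Let $W(R)$ be the maximum of $\varepsilon(U)$ over the upper sets of $R$. By Gaussian concentration,
$$
P\{|W(R)-EW(R)|>x\sqrt{|R|}\}\le2e^{-x^2/2},\qquad \operatorname{var}W(R)\le|R|. \tag{6}
$$
By symmetry, all statements about $W$ also hold for lower sets and for $-\varepsilon$.

The next lemma is a Gaussian form of the discrepancy bounds of Shor (1986) and Leighton and Shor (1989); see also Ding and Wirth (2023). The exponent $3/4$ and the multiscale constructions come from that literature. A proof is included for the form needed here.

**Lemma A.5.** *Let $R$ be an $a\times b$ rectangle with $a,b\le n$, and let $n$ be large. Then $EW(R)\le C\sqrt{ab}\,L$. If $a$ divides $b$ and $a\ge n^{1/3}$, then also $EW(R)\ge c\sqrt{ab}\,L$.*

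*Proof.* Map $R$ affinely onto the diamond $\{(s,y):|y|\le\min(s,1-s)\}$, so that its two increasing directions point upward. Represent the noise of a pixel as $\sqrt{2ab}$ times the integral of a white noise over its image. Let $X(g)$ be the integral of this white noise over the part of the diamond above the graph of $g$. Then
$$
\operatorname{var}\{X(g)-X(\bar g)\}\le\|g-\bar g\|_1,
$$
with equality if both graphs lie in the diamond. There are at most $4^n$ upper sets. Each is the region above a 1-Lipschitz function $g$ with $g(0)=g(1)=0$.

*Upper bound.* Let $J=\lceil\log_2n\rceil$ and $\alpha=J^{-1/2}$. Let $g_j$ interpolate $g$ linearly at the multiples of $2^{-j}$. The numbers $e_j=\|g_{j+1}'-g_j'\|_2$ satisfy $\sum e_j^2\le1$, by orthogonality. Obtain $\hat g_j$ by rounding the node values of $g_j$ down to multiples of $\alpha2^{-j}$. Then $\hat g_0=0$.

In units of $\alpha2^{-j-1}$, the values of $\hat g_{j+1}-\hat g_j$ at its fewer than $2^{j+1}$ interior nodes are integers. Their absolute values sum to at most $2^jb_j$, where $b_j=4+e_j/\alpha$. Consequently
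$$
\|\hat g_{j+1}-\hat g_j\|_1\le\alpha2^{-j}b_j,\qquad \sum_{j<J}b_j\le5J .
$$
Code an integer $z$ with $|z|+2$ bits. Then $(\hat g_1,\dots,\hat g_{j+1})$ has a prefix code of length at most $2^{j+1}B_j$, where $B_j=\sum_{i\le j}2^{i-j}b_i$.

For each codeword at stage $j$, let $\xi$ be the standardized increment $X(\hat g_{j+1})-X(\hat g_j)$. Let $Z_j$ be the maximum over codewords of $(\xi^2-4\cdot\text{length})_+$. Since $Ee^{\xi^2/4}\le\sqrt2$, Kraft's inequality gives $EZ_j\le4$. Put $Z=\sum_j2^{-j}Z_j$, so that $EZ\le8$. Simultaneously for all $g$,
$$
\sum_{j<J}|X(\hat g_{j+1})-X(\hat g_j)|\le\sqrt{\alpha(8+Z)}\sum_{j<J}B_j\le10J^{3/4}\sqrt{8+Z}.
$$
Finally, $\|g-\hat g_J\|_1\le2/n$. The maximum of $|X(g)-X(\hat g_J)|$ over at most $4^n$ functions therefore has bounded mean. Since $EX(0)=0$, the upper bound follows.

*Lower bound.* By merging pixels in groups of $b/a$, we may assume $a=b$. Now choose $J$ with $4^J\le a<4^{J+1}$, and let $\alpha=1/(4\sqrt J)$. Assign signs $\omega_I$ to the 4-adic intervals $I\subset[0,1]$ of levels $0\le j<J$. Let $\Lambda_I(s)=\operatorname{dist}(s,I^c)$, whose integral is $|I|^2/4$.

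Start from $g_0=0$. Call an interval $I$ of level $j$ *active* if its ancestors are active and $|g_j'|\le1/2$ on $I$. Put
$$
g_{j+1}=g_j+\alpha\sum_{I\text{ active, of level }j}\omega_I\Lambda_I .
$$
The function $g_\omega=g_J$ is 1-Lipschitz. Under Lebesgue measure, $(g_j')$ is a martingale with increments bounded by $\alpha$. Kolmogorov's inequality therefore gives $\sum_{I\text{ active}}|I|\ge3J/4$ for every $\omega$.

For two sign assignments $\omega,\bar\omega$, let $\mathcal D$ be the set of active intervals on which they differ, while agreeing on all ancestors. These intervals are disjoint. On $I\in\mathcal D$, the finer terms cancel at most one third of the integral of $2\alpha\Lambda_I$. Hence
$$
\|g_\omega-g_{\bar\omega}\|_1\ge\frac\alpha3\sum_{I\in\mathcal D}|I|^2 .
$$
Take independent standard normal variables $\xi_{I,\omega}$, indexed by $I$ and by the signs on $I$ and its ancestors. Define
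$$
X^*_\omega=\sqrt{\alpha/8}\sum_{I\text{ active}}|I|\,\xi_{I,\omega}.
$$
Then $\operatorname{var}(X^*_\omega-X^*_{\bar\omega})\le(\alpha/3)\sum_{\mathcal D}|I|^2$. Choosing the signs greedily from the top shows that $E\max X^*_\omega\ge c\sqrt\alpha J$. By the Sudakov–Fernique inequality, $E\max X(g_\omega)\ge cJ^{3/4}$.

The pixels whose centers lie above $g_\omega$ form an upper set. It differs from the region above $g_\omega$ by an area of at most $4/a$. There are at most $2^a$ sign assignments, so this replacement changes the expected maximum by at most $C$. ∎

*Proof of (b).* The risk equals $E\|\Pi\varepsilon\|^2$, and $\|\Pi\varepsilon\|$ is the maximum of $\langle\varepsilon,A\rangle$ over monotone $A$ with $\|A\|\le1$. Reverse both coordinates, so that monotone means nonincreasing and $W$ refers to lower sets.

For the upper bound it suffices to consider $A\ge0$, by treating positive and negative parts separately. Let $R_{ij}$ be the part of the grid in $[2^i,2^{i+1})\times[2^j,2^{j+1})$, and let $a_{ij}$ be the entry of $A$ at $(2^i,2^j)$. Decomposing $A$ into level sets gives $\langle\varepsilon,A\rangle\le\sum a_{ij}W(R_{ij})$.

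On the disjoint sets $(2^{i-1},2^i]\times(2^{j-1},2^j]$ we have $A\ge a_{ij}$. Thus $\sum2^{i+j}a_{ij}^2\le4\|A\|^2$. The Cauchy–Schwarz inequality, Lemma A.5 and (6) now yield
$$
E\|\Pi\varepsilon\|^2\le C\sum_{i,j}2^{-i-j}EW(R_{ij})^2\le C(\ln n)^2L^2 .
$$

For the lower bound, let $J=\lfloor\log_2n\rfloor$ and $J/2\le i,j<J$. Form $D_{ij}$ from $[1,2^{i+1}]\times[1,2^{j+1}]$ by replacing the block $(2^i,2^{i+1}]\times(2^j,2^{j+1}]$ with the lower set of that block having the largest noise sum. The matrix $A=\sum2^{-(i+j)/2}1_{D_{ij}}$ is monotone. Its entry at $(x,y)$ is at most $C/\sqrt{xy}$, so $\|A\|\le C\ln n$.

Lemma A.5 gives $E\langle\varepsilon,A\rangle\ge c(\ln n)^2L$. Therefore $E\|\Pi\varepsilon\|\ge cL\ln n$, and (b) follows. ∎

*Proof of (a).* We return to the original orientation. Let $G$ be the truncation of $\tilde F$ to $[0,1]$. Then $\tilde F-G$ is monotone, and $\|\tilde F-G\|\le\|\tilde F-F\|$. With $R$ the whole grid, the projection inequality gives
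$$
\|\tilde F-F\|^2\le\langle\varepsilon,\tilde F-F\rangle\le W(R)-\langle\varepsilon,F\rangle+\|\Pi\varepsilon\|\,\|\tilde F-F\| .
$$
Hence $E\|\tilde F-F\|^2\le2EW(R)+E\|\Pi\varepsilon\|^2\le CnL$.

For the lower bound, let $2c_0$ be the lower constant in Lemma A.5, and set
$$
r=\lfloor\sqrt{c_0nL}\rfloor,\qquad K=\lceil n/r\rceil,\qquad h=\frac1{2K}.
$$
Cut the grid into $r\times r$ blocks indexed by $1\le u,v\le K$; those with $u=K$ or $v=K$ may be incomplete. Let $F=h(u+v-2)$ on block $(u,v)$.

By Lemma A.5, (6) and a union bound, the following two statements hold with probability tending to one.

1. $W(Q)\ge c_0rL$ for every complete block $Q$.
2. $|\varepsilon(D)|\le C_0\sqrt{|R|}\,L$ for every rectangle $R$ and every upper or lower set $D$ of $R$.

Assume both. Fix an integer $s\in[K/2,K]$, and put
$$
\lambda_s=h(s-3/2),\qquad U_s=\{F>\lambda_s\},\qquad \tilde U_s=\{\tilde F>\lambda_s\}.
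$$
The residual $Y-\tilde F$ has nonpositive sum on every upper set and zero sum on $\tilde U_s$. It follows that $\tilde U_s$ maximizes $\Gamma(U)=\sum_U(Y_{ij}-\lambda_s)$ over all upper sets $U$.

Adding to $U_s$ the best upper set of each of the $s-1$ blocks with $u+v=s$ produces an upper set. These blocks are complete, and on them $F-\lambda_s=-h/2$. Since $hr^2/2\le c_0rL/4$, statement 1 gives
$$
\Gamma(\tilde U_s)-\Gamma(U_s)\ge c_0nL/8. \tag{7}
$$

On the other hand, the left side of (7) is at most $\sum_Q|\varepsilon(D_Q)|$, where $D_Q=Q\cap(\tilde U_s\triangle U_s)$. Each $D_Q$ is an upper or a lower set of $Q$. Fix $\eta\in(0,1)$. At most $|\tilde U_s\triangle U_s|/(\eta r^2)$ blocks have $|D_Q|\ge\eta r^2$, and by statement 2 each contributes at most $C_0rL$.

Suppose instead that $0<|D_Q|<\eta r^2$. A pixel of $D_Q$ at position $(x,y)$, counted from the relevant corner, has $xy<\eta r^2$. So $D_Q$ is covered by two disjoint rectangles of area at most $\sqrt\eta\,r^2$, and it contributes at most $2C_0\eta^{1/4}rL$. Such a block is either incomplete or cut by $\tilde U_s$. Each diagonal $u-v=\text{const}$ contains at most one cut block, so there are at most $4K$ such blocks in all.

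Using $Kr\le2n$, we obtain from (7) that
$$
\frac{c_0n}8\le C_0\Bigl(\frac{|\tilde U_s\triangle U_s|}{\eta r}+16\eta^{1/4}n\Bigr).
$$
Choosing $\eta$ to be a small constant gives $|\tilde U_s\triangle U_s|\ge cnr$.

The levels $\lambda_s$ are $h$ apart and at distance at least $h/2$ from the values of $F$. A pixel lying in $\nu$ of the sets $\tilde U_s\triangle U_s$ therefore has squared error at least $\nu h^2/4$. Summing over the at least $K/2$ values of $s$ gives
$$
\|\tilde F-F\|^2\ge c\,h^2Knr\ge c\,r^2\ge c\,nL
$$
with probability tending to one. This completes the proof. ∎
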